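\documentclass[aps,amsfonts,pra,twocolumn,showpacs,floatfix]{revtex4}
\usepackage{amsmath,amssymb}

\def\ket#1{\vert#1\rangle}
\def\bra#1{\langle#1\vert}
\def\ketbra#1{\vert#1\rangle\langle#1\vert}
\def\ipr#1#2{\langle#1\vert#2\rangle}
\def\Tr{{\rm Tr}\,}
\def\Ex{\mathbb{E}\,}
\def\eps{\varepsilon}

\begin{document}
\title{Measuring the geometric measure of entanglement with one universal witness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The geometric measure of entanglement of a known pure state is, up to a sign,
the mean value of a witness tailored to that state. Here a single observable on
$N$ copies is shown to serve for all pure states at once. One measurement of it
gives the geometric measure to accuracy $\eps$, with failure probability
$\delta$, for $N=O(\eps^{-2}\ln(1/\eps\delta))$, whatever the number of parties
and their dimensions. This is optimal up to a logarithm, and up to a constant
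when $\delta\le\eps$. The best previous bound independent of system size was
exponential in $\eps^{-5}$. A similar witness gives the convex-hull measure of
mixed states of rank $r$ from $O(r^2\ln r)$ copies at fixed accuracy, which is
also optimal up to logarithms.
\end{abstract}
\pacs{03.67.Mn, 03.65.Ud}

\maketitle

\noindent
{\it Introduction\/}:
The geometric measure of entanglement quantifies how poorly a state is
approximated by product states~\cite{Shimony,BarnumLinden,WG}. Wei and
Goldbart~\cite{Source} observed that for a pure state $\ket{\psi}$ it equals
minus the mean value of the witness $\Lambda_{\max}^2\openone-\ketbra{\psi}$,
where $\Lambda_{\max}$ is the largest overlap of $\ket{\psi}$ with a product
state. To build this witness one must already know $\ket{\psi}$ and
$\Lambda_{\max}$. For mixed states they asked for a single witness tied to the
value of the measure. Later work showed how to turn a measured witness into a
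lower bound on the measure~\cite{GRW,EBA}, but the quality of the bound
depends on how well the witness suits the state.

For an unknown state one can measure several copies jointly. For bipartite pure
states the task is then to estimate the largest eigenvalue of a marginal, and
$O(\eps^{-2})$ copies give accuracy $\eps$~\cite{OW}. For many parties, the
two-copy product test~\cite{HM,SW}, whose worst case is now known
exactly~\cite{BJW}, fixes the measure only up to a constant factor. Its
$k$-copy version was analyzed for two parties by She and Yuen~\cite{SY}, and
Weinbrenner {\it et al.}~\cite{Hier} proved that it determines the measure as
$k\to\infty$ for any fixed system. Learning the closest product state takes a
number of copies that grows with the system~\cite{Bakshi,BHN}. Recently Bao,
Helsen and Nguyen~\cite{BHN} obtained the first bound independent of system
size: $2^{\widetilde O(\eps^{-5})}\ln(2/\delta)$ copies decide, with failure
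probability $\delta$, between two thresholds for $\Lambda_{\max}^2$ that lie
$\eps$ apart.

In this paper we reduce that number to $O(\eps^{-2}\ln(1/\eps\delta))$. There
are two steps. The first is a sharp bound on the $k$-copy product test that
involves neither the number of parties nor their dimensions. The second is a
way to read off the exponentially small acceptance probability of that test
without repeating it exponentially often. The result is a state-independent
witness, Eq.~(\ref{eq:W}), whose mean value and single-shot accuracy are given
by Eqs.~(\ref{eq:main}) and~(\ref{eq:copies}). We then treat the convex-hull
measure of mixed states, Eqs.~(\ref{eq:mixedmain}) and~(\ref{eq:mixedcopies}),
for which we know of no earlier bound independent of system size.

\smallskip\noindent
{\it Geometric measure of entanglement {\rm (GME)}\/}:
Let ${\cal H}={\cal H}_1\otimes\cdots\otimes{\cal H}_n$, with arbitrary finite
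dimensions $d_i$. We write $\psi$ for $\ketbra{\psi}$, and $\ket{\phi}$ always
denotes a normalized product state. For any state $\rho$ put
\begin{equation}
G(\rho)\equiv1-\max_{\phi}\bra{\phi}\rho\ket{\phi}.
\end{equation}
The GME of a pure state is $E(\psi)\equiv G(\psi)=1-\Lambda_{\max}^2$. For a
mixed state the GME is the convex hull
\begin{equation}
E(\rho)\equiv\min\sum\nolimits_x q_xE(\psi_x),
\end{equation}
the minimum being over decompositions $\rho=\sum_xq_x\psi_x$~\cite{WG}. For
mixed states $G$ and $E$ differ. The former is the quantity tested in
Ref.~\cite{BHN}, and we shall estimate both.

\smallskip\noindent
{\it Product test on $k$ copies\/}:
Let $P_k^{(i)}$ project onto the symmetric subspace of
${\cal H}_i^{\otimes k}$. The test has accepting projector and acceptance
probability
\begin{equation}
\Pi_k\equiv\bigotimes_{i=1}^nP^{(i)}_k,\qquad
p_k(\rho)\equiv\Tr\big(\Pi_k\rho^{\otimes k}\big).
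\end{equation}
For a pure state, let $\psi_{[k]}$ be the projector $\psi$ acting on the $k$th
copy, and define
\begin{equation}\label{eq:mu}
\mu_k\equiv\|\Pi_k\psi_{[k]}\Pi_k\|=\|\psi_{[k]}\Pi_k\psi_{[k]}\|.
\end{equation}
The two operator norms agree because $\|M^\dagger M\|=\|MM^\dagger\|$. The
sequences $p_k$ and $\mu_k$ are the first and third hierarchies of
Ref.~\cite{Hier}.

We first recall why $\mu_l$ is eventually no larger than $\Lambda_{\max}^2$. By
Schur's lemma, $\Pi_l=D_l\int d\phi\,\phi^{\otimes l}$, where each factor of
$\phi$ is Haar distributed and $D_l=\prod_i\binom{l+d_i-1}{l}$. Hence
\begin{equation}\label{eq:limit}
\mu_{l+1}=D_{l+1}\Big\|\int d\phi\,|\ipr{\phi}{\psi}|^2\phi^{\otimes l}\Big\|
\le\frac{D_{l+1}}{D_l}\Lambda_{\max}^2,
\end{equation}
and $D_{l+1}/D_l\to1$. This estimate is useful only when $l$ exceeds the size of
the system. We shall use it only in the limit $l\to\infty$, and return to
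finite $k$ by comparing neighboring levels.

Consider one party, and let $T_j$ exchange its copies $j$ and $k+1$. Splitting
the permutations of $k+1$ objects into cosets gives
$(k+1)P_{k+1}=(\openone+\sum_{j\le k}T_j)P_k$. Multiply on the left by $P_k$.
Since $P_kT_jP_k$ does not depend on $j$, we obtain
\begin{equation}\label{eq:oneparty}
P_kT_kP_k=P_{k+1}-\frac1k\,(P_k-P_{k+1}).
\end{equation}
Now let $T$ exchange the {\it entire\/} copies $k$ and $k+1$. Then
$\Pi_kT\Pi_k$ is the tensor product of the $n$ operators~(\ref{eq:oneparty}).
On the range of $\Pi_k\otimes\openone$ its eigenvalues are $(-1/k)^\nu$, where
$\nu$ counts the parties in the sector $P_k-P_{k+1}$. The sector $\nu=0$ is the
range of $\Pi_{k+1}$. The eigenvalue for $\nu=1$ is negative, so every other
sector has eigenvalue at most $1/k^2$. Thus, for every $n$,
\begin{equation}\label{eq:key}
\Pi_kT\Pi_k\le\Big(1-\frac1{k^2}\Big)\Pi_{k+1}+\frac1{k^2}\,\Pi_k .
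\end{equation}

Choose a unit vector $\ket{\Psi}$ in the range of $\Pi_k$ with
$\bra{\Psi}\psi_{[k]}\ket{\Psi}=\mu_k$, and take the mean of
Eq.~(\ref{eq:key}) in $\ket{\Psi}\ket{\psi}$. The left side gives $\mu_k$. The
mean of $\Pi_{k+1}$ is at most $\mu_{k+1}$, by the second form in
Eq.~(\ref{eq:mu}). Therefore
\begin{equation}
1-\mu_k\ge(1-k^{-2})(1-\mu_{k+1}).
\end{equation}
Iterating, and using Eq.~(\ref{eq:limit}) together with
$\prod_{j\ge k}(1-j^{-2})=1-1/k$, we arrive at
\begin{equation}\label{eq:mubound}
\mu_k\le1-\Big(1-\frac1k\Big)E(\psi).
\end{equation}
This is a de Finetti bound for tests of rank one. It may be compared with the
dimension-free bosonic de Finetti theorem of Ref.~\cite{JWX}, which has error
$O(k^{-1/2})$ in Hilbert--Schmidt norm.

To pass to $p_k$, note that $p_k$ is the mean of $\Pi_k$ in the vector
$(\Pi_{k-1}\ket{\psi}^{\otimes(k-1)})\ket{\psi}$, whose squared norm is
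$p_{k-1}$. Hence $p_k\le\mu_kp_{k-1}$. For a mixed state $\rho$, take a
purification $\psi$ and regard the purifying system as party $n+1$. Maximizing
over that party's vector shows that $E(\psi)=G(\rho)$. Moreover
$p_k(\psi)=p_k(\rho)$. Indeed, on $\ket{\psi}^{\otimes k}$ a permutation of the
purifying systems acts as the inverse permutation of the copies of ${\cal H}$,
which $\Pi_k$ absorbs. So for every state $\rho$,
\begin{equation}\label{eq:pk}
p_k(\rho)\le\prod_{j=1}^k\Big[1-\Big(1-\frac1j\Big)G(\rho)\Big].
\end{equation}
The case $k=2$ is in Ref.~\cite{BJW}. With
$h_k\equiv\sum_{j\le k}1/j\le1+\ln k$, the inequality of arithmetic and
geometric means gives
\begin{equation}\label{eq:root}
p_k(\rho)^{1/k}\le1-\Big(1-\frac{h_k}{k}\Big)G(\rho).
\end{equation}

\smallskip\noindent
{\it Universal entanglement witness\/}:
Since $\Pi_k\ge\phi^{\otimes k}$, we also have $p_k^{1/k}\ge1-G$. So
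$p_k^{1/k}$ approximates $1-G$, but $p_k$ is typically too small to sample. The
remedy is to take the $k$th root of an operator instead. Given $N\ge k$ copies,
let $\Pi_S$ be the projector $\Pi_k$ acting on a subset $S$ of $k$ of them.
Define
\begin{equation}\label{eq:W}
A\equiv\binom Nk^{-1}\sum_{|S|=k}\Pi_S,\qquad
{\cal W}_{N,k}\equiv\kappa\,\big(A^{1/k}-\openone\big),
\end{equation}
where $\kappa\equiv(N-k+1)/N$. Note that $0\le A\le\openone$, that
$\Tr(A\rho^{\otimes N})=p_k(\rho)$, and that nothing in Eq.~(\ref{eq:W}) refers
to the state.

We shall use the fact that $a^{1/k}$, $\ln a$ and $-1/a$ are operator
monotone~\cite{Bhatia}. Applying such functions to an operator that dominates a
whole family is a device familiar from universal coding~\cite{Hayashi}, and
averages of noncommuting tests are used in Ref.~\cite{HLM}.

Fix a product state $\phi$, and let $X\equiv\sum_{j=1}^N\phi_{[j]}$ count the
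copies found in it. As $\Pi_S\ge\prod_{j\in S}\phi_{[j]}$, we have
$A\ge\binom Xk/\binom Nk$. On an eigenspace with $X\ge k$, this ratio is a
product of the $k$ factors $1-(N-X)/(N-j)$, $0\le j<k$. The smallest of them is
\begin{equation}
Y\equiv1-\frac{1-X/N}{\kappa}.
\end{equation}
On the other eigenspaces $Y\le0$. With $Y_+$ the positive part of $Y$, it
follows that
\begin{equation}\label{eq:dom}
A\ge Y_+^k .
\end{equation}
Operator monotonicity gives $A^{1/k}\ge Y$, that is,
\begin{equation}
{\cal W}_{N,k}\ge\frac1N\sum_{j=1}^N\phi_{[j]}-\openone
\quad\mbox{for every product $\phi$.}
\end{equation}
Taking $\phi$ to be the closest product state to $\rho$, we find
$\Tr({\cal W}_{N,k}\,\rho^{\otimes N})\ge-G(\rho)$. In the other direction,
concavity of $a^{1/k}$ shows that the mean of $A^{1/k}$ is at most $p_k^{1/k}$,
to which Eq.~(\ref{eq:root}) applies.

These two bounds give the central result. For every state $\rho$, on any number
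of parties of any dimensions,
\begin{equation}\label{eq:main}
(1-\eta)\,G(\rho)\le-\Tr\big({\cal W}_{N,k}\,\rho^{\otimes N}\big)\le G(\rho),
\end{equation}
where
\begin{equation}
\eta\equiv\frac{k-1}{N}+\frac{h_k}{k}.
\end{equation}
The choice $k=\lceil\sqrt{N(1+\ln N)}\,\rceil$ makes
$\eta\le2\sqrt{(1+\ln N)/N}$. Once $\eta<1$, the mean of ${\cal W}_{N,k}$ is
zero on copies of a pure product state and negative on copies of {\it every\/}
entangled pure state. Its magnitude is the GME, to within a {\it relative\/}
error $\eta$.

\smallskip\noindent
{\it Accuracy of a single measurement\/}:
Measure $A^{1/k}$ once on $\rho^{\otimes N}$, and call the outcome $y$. The
corresponding value of $-{\cal W}_{N,k}$ is $g=\kappa(1-y)$. Let $s>0$. We use
twice the elementary bound
\begin{equation}\label{eq:elem}
\Big(\frac{u}{u+s}\Big)^k\le e^{-ks}\qquad(u\ge0,\ u+s\le1).
\end{equation}

First let $u$ be the right side of Eq.~(\ref{eq:root}), so that
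$\kappa(1-u)\ge G-\eta$. The event $g<G-\eta-s$ implies $y>u+s$, and it is
empty if $u+s>1$. Otherwise Markov's inequality for $y^k$, whose mean is
$p_k\le u^k$, gives
\begin{equation}\label{eq:tail1}
\Pr[g<G-\eta-s]\le e^{-ks}.
\end{equation}

Next let $u=1-(G+2s)/\kappa$. The event $g>G+2s$ is the event $y<u$, so we may
assume $u>0$. Its projector is at most $2u^k(A+u^k)^{-1}$. By
Eq.~(\ref{eq:dom}) and operator monotonicity, this is at most
$2u^k(Y_+^k+u^k)^{-1}$. For the closest product state $\phi$, the count $X$ is
binomial with mean $N(1-G)$. By Hoeffding's inequality~\cite{Hoeffding},
$1-X/N\le G+s$ except with probability $e^{-2Ns^2}$, and in that case
$Y\ge u+s$. Equation~(\ref{eq:elem}) now yields
\begin{equation}\label{eq:tail2}
\Pr[g>G+2s]\le2e^{-ks}+2e^{-2Ns^2}.
\end{equation}

Given $\eps,\delta\in(0,1/2)$, put
$\ell=\max\{2\ln(9/\eps),\ln(5/\delta)\}$ and choose
\begin{equation}
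s=\eps/3,\quad k=\lceil3\ell/\eps\rceil,\quad N=\lceil3k/\eps\rceil .
\end{equation}
We have $1+\ln(3\ell/\eps)\le\ln(9/\eps)+\ell/2\le\ell$, and $(1+\ln x)/x$
decreases for $x\ge1$. Hence $h_k/k\le\eps/3$ and $\eta\le2\eps/3$. The
probabilities~(\ref{eq:tail1}) and~(\ref{eq:tail2}) sum to at most
$5e^{-\ell}\le\delta$. We conclude that {\it a single measurement of
$-{\cal W}_{N,k}$ on\/}
\begin{equation}\label{eq:copies}
N=O\Big(\frac1{\eps^2}\ln\frac1{\eps\delta}\Big)
\end{equation}
{\it copies returns $G(\rho)$ to within $\eps$, with probability at least
$1-\delta$.} This covers the GME of pure states, and it solves the tolerant
testing problem of Ref.~\cite{BHN} for all states.

No procedure can do much better, even for two qubits. For $\eps\le1/16$, the
states $\sqrt a\,\ket{00}+\sqrt{1-a}\,\ket{11}$ with $a=3/4\pm2\eps$ have GMEs
that differ by $4\eps$. Their squared overlap is at least $e^{-c\eps^2}$, for an
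absolute constant $c$. By the Helstrom bound, any attempt to tell them apart
from $N$ copies errs with probability at least $e^{-cN\eps^2}/4$. So
$N\ge\ln(1/4\delta)/(c\eps^2)$ is necessary, which matches
Eq.~(\ref{eq:copies}) up to a constant whenever $\delta\le\eps$.

\smallskip\noindent
{\it Some illustrative examples\/}:
The maximally entangled state of two $d$-level systems has $E=1-1/d$ and
\begin{equation}
p_k=\frac1{d^k}\binom{k+d-1}{k}=\prod_{j=1}^k\frac{j+d-1}{jd}.
\end{equation}
This is exactly the right side of Eq.~(\ref{eq:pk}). Since
$\mu_k\ge p_k/p_{k-1}$, Eq.~(\ref{eq:mubound}) is an equality too. Thus, among
all multipartite pure states with $\Lambda_{\max}^2=1/d$, this bipartite one is
the likeliest to pass the product test, for every $k$. For $d=2$ we get
$p_k^{1/k}=(k+1)^{1/k}/2$, so the logarithm in Eq.~(\ref{eq:root}) cannot be
dropped.

For the $n$-qubit GHZ state, expansion in Dicke states gives
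$p_k=2^{-k}\sum_{t=0}^k\binom kt^{2-n}$. Additional parties only bring
$p_k^{1/k}$ closer to $\Lambda_{\max}^2=1/2$.

Finally, $N=10^4$ and $k=320$ give $\eta<0.06$. The mean of
$-{\cal W}_{N,k}$ then lies within $6\%$ of $1/2$ for the GHZ state and within
$6\%$ of $5/9$ for the three-qubit W state. The same guarantee holds for an
unknown pure state of any number of qubits.

\smallskip\noindent
{\it Mixed states\/}:
Because $G$ is positive on separable states that are not pure, the convex hull
$E(\rho)$ needs a different witness. Suppose that $\rho$ has rank at most $r$,
and let $\ket{\psi}\in{\cal H}\otimes\mathbb C^r$ purify it. For $m\ge r$, the
decompositions of $\rho$ into $m$ pure states correspond to isometries
$V:\mathbb C^r\to\mathbb C^m$, through
$V\ket{\psi}=\sum_x\sqrt{q_x}\,\ket{\psi_x}\ket{x}$. Put
$e(V)\equiv\sum_xq_xE(\psi_x)$. Then $e(V)\ge E(\rho)$, and
\begin{equation}\label{eq:eV}
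1-e(V)=\max_{\phi_1,\dots,\phi_m}
\bra{\psi}V^\dagger\Big(\sum_x\phi_x\otimes\ketbra{x}\Big)V\ket{\psi}.
\end{equation}
It follows that $|e(V)-e(V')|\le2\|V-V'\|$. We claim that
\begin{equation}\label{eq:few}
\min_Ve(V)\le E(\rho)+\gamma,\qquad
\gamma\equiv\begin{cases}0,&m\ge r^2,\\ r/m,&r\le m<r^2.\end{cases}
\end{equation}

The first case is the standard consequence of Carath\'eodory's
theorem~\cite{Uhlmann}. For the second we combine the fidelity form of the
GME~\cite{SKB} with leverage-score sampling~\cite{SS}. Write
$f_m\equiv1-\min_Ve(V)$ and $F\equiv1-E(\rho)$. Given $m$ product states and
weights $w_x\ge0$, let $\ket{b_x}\equiv\ipr{\phi_x}{\psi}\in\mathbb C^r$ and
$Q\equiv\sum_xw_x\ketbra{b_x}$. The singular value decomposition and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\Tr\sqrt Q=\max_V\Big|\sum_x\sqrt{w_x}\bra{x}V\ket{b_x}\Big|
\le\Big(f_m\sum_xw_x\Big)^{1/2}.
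\end{equation}
Start from an optimal $V$ and optimal $\phi_x$ with $r^2$ terms, with phases
such that $\bra{x}V\ket{b_x}\ge0$. Take $w_x=\bra{x}V\ket{b_x}^2/F$. Then
$\sum_xw_x=1$ and $\Tr\sqrt Q\ge\sqrt F$.

Work on the support of this $Q$, of dimension $r'\le r$. Draw $m$ labels
independently with probabilities $\pi_x=w_x\bra{b_x}Q^{-1}\ket{b_x}/r'$, and
give each drawn label the weight $w_x/(m\pi_x)$. The total weight has mean at
most $1$. Let $\widehat Q$ be the resulting operator. Then
$\Gamma\equiv Q^{-1/2}\widehat QQ^{-1/2}$ is $r'/m$ times a sum of $m$
independent rank-one projectors, and
\begin{equation}
\Ex\Gamma=\openone,\qquad\Ex(\Gamma-\openone)^2=\frac{r'-1}{m}\openone .
\end{equation}
Now $\Tr\widehat Q^{1/2}=\|Q^{1/2}\Gamma^{1/2}\|_1\ge\Tr(Q^{1/2}\Gamma^{1/2})$,
and $\sqrt a\ge1+\frac12(a-1)-\frac12(a-1)^2$ for $a\ge0$. Hence
$\Ex\Tr\widehat Q^{1/2}\ge(1-r/2m)\sqrt F$. Equation~(\ref{eq:CS}) bounds the
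same mean by $\sqrt{f_m}$. So $f_m\ge F-r/m$, which proves Eq.~(\ref{eq:few}).

We next estimate $e(V)$ for one fixed $V$, given $\ket{\psi}^{\otimes N}$. Set
\begin{equation}
\beta\equiv\sqrt{4mr\ln(3N)/N},
\end{equation}
and assume that $N$ is large enough for $\beta\le1$. For $0\le t\le N$ let
$k=\lceil\beta t\rceil+1$. Define the $t$-copy observable
$K_t\equiv-t\,{\cal W}_{t,k}$ if $k\le t$, and $K_t\equiv0$ otherwise. On $t$
copies of a pure state $\chi$ it obeys
\begin{subequations}\label{eq:K}
\begin{eqnarray}
\langle K_t\rangle&\le&tE(\chi),\\
\ln\langle e^{-\beta K_t}\rangle&\le&-\beta tE(\chi)+\beta^2t+\beta+h_N.
\end{eqnarray}
\end{subequations}
If $k>t$, both bounds hold because $t\le\beta t+1$. If $k\le t$, the first is
Eq.~(\ref{eq:main}). For the second, put $z=\beta(t-k+1)\le k-1$. The function
$\exp(za^{1/k})$ is concave on $[0,1]$, as its second derivative has the sign of
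$za^{1/k}-(k-1)$. Jensen's inequality and Eq.~(\ref{eq:root}) then give
$\ln\langle e^{-\beta K_t}\rangle\le-z(1-h_k/k)E(\chi)$. It remains to use
$k-1\le\beta t+1$ and $t/k\le1/\beta$.

Apply $V$ to each purifying system and measure the label $x$. This leaves $N_x$
copies of $\psi_x$. Measure $K_{N_x}$ on each of these $m$ groups, and let $J$
be the sum of the outcomes. The quantity $\sum_xN_xE(\psi_x)$ is a sum of $N$
independent variables in $[0,1]$, each of mean $e(V)$. Therefore
Eqs.~(\ref{eq:K}) and Hoeffding's lemma~\cite{Hoeffding} give
\begin{subequations}\label{eq:J}
\begin{eqnarray}
\Ex J&\le&Ne(V),\label{eq:Ja}\\
\ln\Ex e^{-\beta J}&\le&-\beta Ne(V)+\tfrac98\beta^2N+m(1+h_N).\qquad
\label{eq:Jb}
\end{eqnarray}
\end{subequations}

The measurements for different $V$ are incompatible, but they can be merged at
the level of operators. Let $M_V(J)$ be the positive operators that describe the
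measurement for $V$, and put $Z_V\equiv\sum_Je^{-\beta J}M_V(J)$. Let ${\cal N}$
be a $(1/N)$-net of the isometries in operator norm. By the usual volume
argument we may take $|{\cal N}|\le(3N)^{2mr}$. Define
\begin{equation}
{\cal O}\equiv-\frac1{\beta N}\ln\Big(\sum_{V\in{\cal N}}Z_V\Big)
-\frac2N-\gamma .
\end{equation}
The logarithm is operator monotone and operator concave, so the operator Jensen
inequality~\cite{Choi} gives, for each $V\in{\cal N}$,
\begin{equation}
\ln\sum_{V'\in{\cal N}}Z_{V'}\ge\ln Z_V\ge-\beta\sum_JJ\,M_V(J).
\end{equation}
Choose $V$ within $1/N$ of a minimizer of $e$. Equations~(\ref{eq:Ja})
and~(\ref{eq:few}) then show that
\begin{equation}\label{eq:Oup}
\langle{\cal O}\rangle\le E(\rho).
\end{equation}
Conversely, sum the exponential of Eq.~(\ref{eq:Jb}) over the net. Using
$e(V)\ge E(\rho)$, $m(1+h_N)+\ln|{\cal N}|\le\beta^2N$ and $2/N\le\beta/2$, we
get
\begin{equation}\label{eq:Olow}
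\big\langle e^{-\beta N{\cal O}}\big\rangle\le
e^{-\beta N[E(\rho)-\gamma-3\beta]}.
\end{equation}
By Jensen's inequality, $\langle{\cal O}\rangle\ge E(\rho)-\gamma-3\beta$.

These bounds hold for every purification of $\rho$, and none has to be
supplied. Tang, Wright and Zhandry~\cite{TWZ} constructed a channel ${\cal R}$,
depending only on $N$, $r$ and $\dim{\cal H}$, with the following property: for
every $\rho$ of rank at most $r$, ${\cal R}(\rho^{\otimes N})$ is the average of
$\psi^{\otimes N}$ over Haar-random purifications in
${\cal H}\otimes\mathbb C^r$. Let
${\cal W}^{(r)}\equiv-{\cal R}^\dagger({\cal O})$, an observable on
${\cal H}^{\otimes N}$. Then {\it for every $\rho$ of rank at most $r$},
\begin{equation}\label{eq:mixedmain}
E(\rho)-\gamma-3\beta\le-\Tr\big({\cal W}^{(r)}\rho^{\otimes N}\big)\le E(\rho).
\end{equation}
Within this class of states, ${\cal W}^{(r)}$ is non-negative on copies of every
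separable state and detects every state with $E(\rho)>\gamma+3\beta$, bound
entangled or not. For $r=\dim{\cal H}$ there is no restriction on $\rho$. This
supplies a single witness tied to the mixed-state GME, as sought in
Ref.~\cite{Source}, at the price of acting on several copies.

Here too one shot suffices. Apply ${\cal R}$, measure ${\cal O}$, and call the
outcome $o$. Equation~(\ref{eq:Olow}) gives
$\Pr[o<E-\gamma-3\beta-s]\le e^{-\beta Ns}$ for all $s>0$. Integrating over $s$
and using $1/(\beta N)\le\beta/4$, we find
$\Ex(E-o)_+\le\gamma+\frac{13}4\beta$. By Eq.~(\ref{eq:Oup}),
$\Ex(o-E)_+\le\Ex(E-o)_+$, so $\Ex|o-E|\le2\gamma+7\beta$. Take
$m=\min\{r^2,\lceil40r/\eps\rceil\}$ and $N$ so large that $\beta\le\eps/140$.
By Markov's inequality, {\it a number\/}
\begin{equation}\label{eq:mixedcopies}
N=O\Big(\frac{r^2\min\{r,1/\eps\}}{\eps^2}\,\ln\frac{2r}{\eps}\Big)
\end{equation}
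{\it of copies gives $E(\rho)$ to within $\eps$, with probability at least
$9/10$.} The median of $O(\ln(1/\delta))$ runs fails with probability at most
$\delta$.

The factor $r^2$ is necessary, up to logarithms. Lee and Jo~\cite{LeeJo}, and
independently Wang (see the account in Ref.~\cite{LeeJo}), proved the following.
There is a constant $\eps_0>0$ such that estimating
$\theta=\Tr\sqrt\tau/\sqrt r$ to within $\eps_0$, with probability $2/3$, for
unknown states $\tau$ on $\mathbb C^r$, requires $\Omega(r^2/\ln^4r)$ copies.
Given copies of $\tau$, apply one Haar-random unitary to all of them, obtaining
$\tau'$, and then the isometry $\ket{i}\mapsto\ket{ii}$. The resulting bipartite
state $\rho$ has rank at most $r$, and
\begin{equation}
1-E(\rho)=\max\sum\nolimits_x\max_i|\ipr{i}{v_x}|^2,
\end{equation}
the outer maximum being over decompositions $\tau'=\sum_x\ketbra{v_x}$. The
choice $\ket{v_x}=\sqrt{\tau'}\ket{x}$ gives $1-E\ge\theta^2$. The inequality
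$|\ipr{i}{v}|^2\le\bra{i}\tau'^{1/2}\ket{i}\bra{v}\tau'^{-1/2}\ket{v}$, valid on
the support of $\tau'$, gives
$1-E\le\Tr\sqrt\tau\,\max_i\bra{i}\sqrt{\tau'}\ket{i}$.

Each of these diagonal entries equals $\Tr\sqrt\tau/r+\bra{v}B\ket{v}$. Here $v$
is a Haar-random unit vector and $B$ is the traceless part of $\sqrt\tau$, so
$\Tr B^2\le1$. Consequently
\begin{equation}
\Ex\bra{v}B\ket{v}^4=\frac{3(\Tr B^2)^2+6\,\Tr B^4}{r(r+1)(r+2)(r+3)}
\le\frac9{r^4}.
\end{equation}
Except with probability $9r^{-1/3}$, all $r$ deviations are at most $r^{-2/3}$,
and then $0\le1-E-\theta^2\le r^{-1/6}$. For large $r$, an estimate of $E$ to
within $\eps_0^2/2$ that succeeds with probability $9/10$ therefore estimates
$\theta$ to within $\eps_0$ with probability $2/3$. It must use
$\Omega(r^2/\ln^4r)$ copies.

\smallskip\noindent
{\it Concluding remarks\/}:
The GME of an unknown pure state, of any size, can be measured with nearly the
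number of copies needed to estimate the bias of a coin. For mixed states the
cost is governed by the rank alone.

Some gaps remain. At fixed $\delta$ we have not decided whether the factor
$\ln(1/\eps)$ in Eq.~(\ref{eq:copies}) is necessary, and we do not claim that
the $\eps$ dependence of Eq.~(\ref{eq:mixedcopies}) is optimal. We have also
counted copies and not gates. A running time polynomial in both the system size
and $1/\eps$ is not to be expected, because the problem is NP-hard at
inverse-polynomial accuracy~\cite{Bakshi}. Equation~(\ref{eq:root}) does,
however, speed up the tester of Ref.~\cite{BHN}, which simply repeats the
$k$-copy product test. With $k=O(\eps^{-1}\ln(1/\eps))$, the acceptance
probabilities at the two thresholds differ by a factor of at least two, and the
larger is at least $\eps^k$. The exponent $\widetilde O(\eps^{-5})$ in the
running time of that tester thus becomes $\widetilde O(\eps^{-1})$.

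\end{document}
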